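# The Pólya functional of convex bodies in every dimension, and sharp comparison of Poincaré–Sobolev constants

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every bounded convex open set $\Omega\subset\mathbb R^N$, $N\ge2$, satisfies
$$\frac{\pi^2}{2(N+1)(N+2)}<\frac{\lambda(\Omega)T(\Omega)}{|\Omega|}<\frac{\pi^2}{12},$$
where $\lambda$ is the first Dirichlet eigenvalue and $T$ is the torsional rigidity. Both constants are sharp. This settles a conjecture of van den Berg, Buttazzo and Pratelli, previously proved only in the plane. More generally, for all $1\le q<p<\infty$ we find the sharp two-sided comparison between the Poincaré–Sobolev constant $\lambda_{p,q}$ and the first eigenvalue of the $p$-Laplacian. We also find the sharp mean-to-max bounds for every power of the extremal function.

## 1. Introduction

Throughout, $\Omega\subset\mathbb R^N$ is a bounded convex open set and $N\ge 2$. We write $\langle f\rangle=|\Omega|^{-1}\int_\Omega f$.

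### 1.1 The Pólya functional

Let $u\in H^1_0(\Omega)$ solve $-\Delta u=1$, let $T=\int_\Omega u$, and let $\lambda$ be the first Dirichlet eigenvalue. Pólya's classical inequality says that $F=\lambda T/|\Omega|\le1$. The constant $1$ is sharp among all open sets, but not among convex ones [3].

Van den Berg, Buttazzo and Pratelli [2, Conjecture 4.2] conjectured that the supremum over convex sets is $\pi^2/12$, approached by slabs. They also conjectured that the infimum is $\pi^2/(2(N+1)(N+2))$, approached by flat cones. The best previous results are the following.

* In every dimension, $T/(|\Omega|\max u)\ge 2/(N(N+2))$ by [12]. With Payne's inequality $\lambda\max u\ge\pi^2/8$ [16], this gives $F\ge\pi^2/(4N(N+2))$; see also [7]. From above, $F\le 1-\varepsilon_N$ for a small $\varepsilon_N>0$ [3].
* Bañuelos and Mariano [4] proved the conjecture for triangles and rectangles.
* Deng [13] recently proved it for $N=2$, together with the planar bound $T/(|\Omega|\max u)\ge1/3$ conjectured in [14].

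Deng's argument for the upper bound appears to adapt to higher dimensions. The lower bound in [13] uses the Airy stress function and mixed areas, which are planar tools.

Fix a convex body in $\mathbb R^{N-1}$ with $0$ in its interior, and let $j_0$ be its gauge. Our slabs and flat cones are
$$\mathcal S_L=\{(x',y): j_0(x')<L,\ 0<y<2\},\qquad \mathcal C_L=\{(x',y):0<y<2(1-j_0(x')/L)\},$$
with $L\to\infty$.

**Theorem 1.** *In every dimension $N\ge2$,*
$$\frac{\pi^2}{2(N+1)(N+2)}<\frac{\lambda T}{|\Omega|}<\frac{\pi^2}{12},\qquad\qquad \frac{T}{|\Omega|\max u}\ge\frac4{(N+1)(N+2)}.$$
*The lower bounds are approached by $\mathcal C_L$, and the upper bound by $\mathcal S_L$.*

### 1.2 Poincaré–Sobolev constants

Fix $1<p<\infty$ and let $p'=p/(p-1)$. For $1\le q\le p$ put
$$\lambda_{p,q}(\Omega)=\min_{0\ne\varphi\in W^{1,p}_0(\Omega)}\frac{\|\nabla\varphi\|_{L^p}^p}{\|\varphi\|_{L^q}^p},\qquad \pi_{p,q}=\lambda_{p,q}((0,1))^{1/p}.$$
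It is convenient to convert these constants into lengths:
$$\ell_q(\Omega)=\frac{\pi_{p,q}}2\,\lambda_{p,q}(\Omega)^{-1/p}\,|\Omega|^{1/p-1/q}.$$
For an interval, $\ell_q$ is half its length. For $q<p$ set
$$\beta=\frac{pq}{p-q},\qquad c_{N,\beta}=\prod_{j=2}^N\Big(1+\frac\beta j\Big)^{-1/\beta}.$$

The sharp comparison with volume and perimeter is known:
$$\frac{|\Omega|}{\operatorname{Per}\Omega}\le\ell_q(\Omega)\le c_{N,\beta}\,\frac{N|\Omega|}{\operatorname{Per}\Omega}.\tag{1}$$
The first inequality is due to Brasco [6]. The second is the Makai-type inequality of Pisante and Prinari [17]; see also [1] for $p=2$, $q=1$. We use (1) only to check sharpness.

We compare the constants with each other. For $q=1$, Briani, Buttazzo and Prinari [10] studied this problem, obtaining non-sharp bounds and analysing thin domains. A different comparison, between eigenvalues with different $p$, was recently proved by Della Pietra [11].

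**Theorem 2.** *The function $q\mapsto\ell_q(\Omega)$ is strictly increasing on $[1,p]$. For $1\le q<p$,*
$$c_{N,\beta}\,\ell_p(\Omega)<\ell_q(\Omega)<\ell_p(\Omega).$$
*The ratio $\ell_q/\ell_p$ tends to $c_{N,\beta}$ along $\mathcal C_L$ and to $1$ along $\mathcal S_L$.*

In particular, the $p$-torsional rigidity $T_p=1/\lambda_{p,1}$ satisfies the sharp bounds
$$\Big(\frac{\pi_{p,p}}2\Big)^p\binom{N+p'}{N}^{1-p}<\frac{\lambda_{p,p}\,T_p}{|\Omega|^{p-1}}<\Big(\frac{\pi_{p,p}}2\Big)^p(1+p')^{1-p}.$$

### 1.3 A structure theorem

Both theorems follow from a description of the distribution of the extremal function. Let $X$ be uniformly distributed in $\Omega$, and $U$ uniformly distributed in $(0,1)$. Random variables appearing in a product are always independent, and $\overset d=$ denotes equality in law.

**Theorem 3.** *Let $1\le q<p$. Let $w$ be a positive extremal for $\lambda_{p,q}(\Omega)$, and let $\psi$ be the positive extremal on $(-1,1)$ with maximum $1$. There is a nonconstant random variable $h\in(0,1]$ such that*
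$$\frac{w(X)}{\max w}\overset d=h^{\beta/q}\,\psi(U),\qquad\qquad \mathbb P(hU>t)\ge(1-t)^N\quad(0<t<1).\tag{2}$$
*Consequently, for every $a>0$,*
$$\prod_{j=2}^N\Big(1+\frac{a\beta}{jq}\Big)^{-1}\le\frac{\langle w^a\rangle}{(\max w)^a\int_0^1\psi^a}<1.\tag{3}$$
*The two bounds in (3) are approached by $\mathcal C_L$ and $\mathcal S_L$, respectively.*

For a very thin domain, one should think of $h$ as the normalized local thickness, and of $hU$ as the normalized distance to the boundary. Theorem 3 says that such a description holds exactly, in law, for every convex set.

For $q=1$, (3) gives the sharp lower bound for the mean-to-max ratio of the $p$-torsion function on convex sets. This is recorded as open in [9, Remark 5.2].

Section 2 gives a short geometric proof of the lower bounds for the Laplacian. Sections 3–5 prove all three theorems in full and do not depend on Section 2.

## 2. The Laplacian: a convex body in two more dimensions

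We prove that $(N+1)(N+2)\,T\ge4|\Omega|\max u$. Payne's inequality then gives the conjectured lower bound for $F$.

By Kennington's theorem [15], the square root of the torsion function of a convex set is concave. We may replace $\Omega$ by $\{u>\varepsilon\}$ and $u$ by $u-\varepsilon$, and let $\varepsilon\to0$ at the end. So assume that $u$ is smooth up to the boundary, with $\nabla u\ne0$ there. Put the origin at a maximum point and set
$$R=\sqrt{2\max u},\qquad \rho=\sqrt{2u+|\nabla u|^2}.$$

Mean curvature always means the sum of the principal curvatures. The level sets of $u$ have mean curvature $H\ge0$. The equation reads $u_{nn}=H|\nabla u|-1$, where $n$ is their unit normal. Hence
$$D^2u(\nabla u,\nabla u)\ge-|\nabla u|^2.\tag{4}$$
Thus $\rho$ is nondecreasing along ascending gradient lines. These lines approach the maximum set, so $\rho\le R$. It follows that $\sqrt{R^2-2u}$ is $1$-Lipschitz, and therefore $2u(x)\ge R^2-|x|^2$ on $\overline\Omega$.

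Consider
$$K=\{(x,z)\in\overline\Omega\times\mathbb R^2:\ |z|^2\le2u(x)\}\subset\mathbb R^{N+2}.$$
This is a smooth convex body of volume $2\pi T$. It contains the ball of radius $R$ about the origin. So $Y\cdot\nu\ge R$ on $\partial K$, where $Y$ is the position vector and $\nu$ the outer normal. Let $H_K\ge0$ be the mean curvature of $\partial K$. The Minkowski formulas give
$$(N+2)|K|=\int_{\partial K}Y\cdot\nu\ge R\,|\partial K|,\qquad (N+1)|\partial K|=\int_{\partial K}(Y\cdot\nu)H_K\ge R\int_{\partial K}H_K.$$

The defining function $|z|^2/2-u(x)$ has Laplacian $3$, and its gradient has length $\rho$ on $\partial K$. By (4),
$$\rho H_K=3-\frac{|z|^2-D^2u(\nabla u,\nabla u)}{\rho^2}\ge2.$$
The surface measure of $\partial K$ projects to $2\pi\rho\,dx$ on $\Omega$, so $\int_{\partial K}H_K\ge4\pi|\Omega|$. Altogether,
$$(N+1)(N+2)\,2\pi T\ge R^2\cdot4\pi|\Omega|,$$
which is the claim. ∎

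## 3. The extremal function and its level sets

### 3.1 Normalization and known facts

Fix $1\le q<p$, so that $1/q=1/p+1/\beta$. Set
$$\kappa=\int_0^1(1-t^q)^{-1/p}dt,\qquad\alpha=\frac{q\kappa^p}{p'}.$$
The function $\psi$ is even and satisfies $-\psi'=\kappa(1-\psi^q)^{1/p}$ on $(0,1)$. Hence $-(|\psi'|^{p-2}\psi')'=\alpha\psi^{q-1}$. Multiply $w$ by a constant so that it solves the same equation:
$$-\Delta_pw=\alpha w^{q-1},\qquad 0<w\in W_0^{1,p}(\Omega).\tag{5}$$

We use the following known facts.

* The solution of (5) is unique and increases with the domain [8].
* By standard regularity theory, $w\in C(\overline\Omega)\cap C^1(\Omega)$, and $w$ is smooth where $\nabla w\neq0$.
* The function $v=w^{(p-q)/p}=w^{q/\beta}$ is concave.

The last fact is [5, Theorem 1.2] for convex domains with $C^2$ boundary; the case $q=1$ is due to Sakaguchi [18]. The general case follows by placing smooth convex sets between $t\Omega$ and $\Omega$, with $0\in\Omega$, and letting $t\uparrow1$.

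By concavity, $\nabla w\ne0$ outside the maximum set. That set is convex, and by (5) it has no interior, so it has measure zero. All intermediate level sets are smooth closed convex hypersurfaces.

The number $R(\Omega)=\max v$ scales like a length. **Until Section 5.3 we dilate and translate $\Omega$ so that $\max w=w(0)=1$.** Define
$$s=w^q=v^\beta,\qquad P=s+\kappa^{-p}|\nabla w|^p,\qquad J=-\alpha^{-1}|\nabla w|^{p-2}\nabla w,\qquad dm=w^{q-1}dx.$$
Here $P$ is the classical $P$-function of Payne and Sperb [16, 19]. We have
$$\operatorname{div}J=w^{q-1},\qquad J\cdot\nabla s=-p'(P-s)\,w^{q-1}.\tag{6}$$

We call the case $\Omega=(-1,1)$ *the model*. There $w=\psi$, $P\equiv1$, and $v$ is the function $b:=\psi^{q/\beta}$.

**Lemma 4.** *We have $J\cdot\nabla P\le0$ in $\{s<1\}$. Moreover, $P\le1$ and $P\not\equiv1$. The open unit ball lies in $\Omega$, and $v(z)\ge b(|z|)$ for $|z|<1$.*

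*Proof.* Let $g=|\nabla w|$, $n=-\nabla w/g$ and $H=\operatorname{div}n\ge0$. Equation (5) reads
$$(p-1)g^{p-2}\partial_ng+g^{p-1}H=\alpha w^{q-1}.$$
It follows that $\partial_nP=-p'(P-s)H\le0$. Since $J$ is a positive multiple of $n$, this is the first claim.

Ascending gradient lines approach the maximum set, where $P=1$. Hence $P\le1$. The mean curvature of a closed hypersurface cannot vanish identically, so $P\not\equiv1$.

Let $\theta=(\psi|_{[0,1]})^{-1}\circ w$. The bound $P\le1$ says that $|\nabla\theta|\le1$ where $\theta>0$. Thus $\theta(z)\le|z|$ on $\overline\Omega$. Since $\theta=1$ on $\partial\Omega$, the last two claims follow. ∎

Testing (5) with $w$ gives $\langle|\nabla w|^p\rangle=\alpha\langle s\rangle$. Therefore
$$\ell_q=\tfrac12\pi_{p,q}\,\alpha^{-1/p}\langle s\rangle^{1/\beta},\qquad \langle P\rangle=(1+q/p')\langle s\rangle.$$
The same identities hold in the model, where $\ell_q=1$ and $P\equiv1$. Hence
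$$\ell_q(\Omega)^\beta=\frac{\langle w^q\rangle}{\int_0^1\psi^q}=\langle P\rangle<1,\qquad\qquad \pi_{p,q}=2\alpha^{1/p}(1+q/p')^{1/\beta}.\tag{7}$$
In particular, $\pi_{p,q}$ is a smooth function of $q\in(1,p)$.

### 3.2 A comparison on each level set

Let $\mathsf B_{a,c}$ denote a Beta random variable, with density proportional to $t^{a-1}(1-t)^{c-1}$ on $(0,1)$. Comparing moments gives the classical rule
$$\mathsf B_{a,c}\,\mathsf B_{a+c,d}\overset d=\mathsf B_{a,c+d}.\tag{8}$$

For $0<\sigma<1$, let $\nu_\sigma$ be the measure $|J|\,d\mathcal H^{N-1}$ on $\{s=\sigma\}$. By (6) and the coarea formula,
$$\int_\Omega \Phi\,dm=\int_0^1\!\!\int\frac{\Phi}{p'(P-\sigma)}\,d\nu_\sigma\,d\sigma\qquad(\Phi\ge0).\tag{9}$$

**Lemma 5.** *Let $0<\sigma<1$, and let $k\in C^1(\sigma,\infty)$ be nonnegative and nonincreasing. For real numbers $\sigma\le s<P$, put*
$$\bar k(s,P)=\mathbb E\,k\big(s+(P-s)\mathsf B_{1,1/p'}\big)=\frac1{p'(P-s)^{1/p'}}\int_s^P\frac{k(t)\,dt}{(P-t)^{1/p}}.$$
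*Then*
$$\int_{\{s>\sigma\}}k(s)\,dm\le\int\bar k(\sigma,P)\,d\nu_\sigma .$$
*Equality holds in the model.*

*Proof.* We may replace $k$ by $k(\cdot+\varepsilon)$ and use monotone convergence. So assume $k\in C^1[\sigma,\infty)$.

The first expression for $\bar k$ gives $\partial_P\bar k\le0$. The second gives $\bar k-p'(P-s)\partial_s\bar k=k(s)$. By (6) and Lemma 4,
$$\operatorname{div}\big(\bar k(s,P)J\big)=k(s)w^{q-1}+\partial_P\bar k\;J\cdot\nabla P\ge k(s)w^{q-1},$$
with equality in the model.

Integrate over $\{\sigma<s<\sigma'\}$ and let $\sigma'\uparrow1$. The inner boundary term tends to zero, because $\bar k$ is bounded and $\nu_{\sigma'}$ has total mass $m(\{s>\sigma'\})\to0$. ∎

## 4. Proof of (2) and (3)

Let $Z=(\mathsf B_{1/\beta,1/p})^{1/\beta}$. Its density on $(0,1)$ is proportional to $(1-z^\beta)^{-1/p'}$.

The first-order equation for $\psi$ shows that $b(U)^\beta=\psi(U)^q\overset d=\mathsf B_{1/q,1/p'}$. Since $1/q=1/\beta+1/p$, rule (8) gives
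$$b(U)\,Z\overset d=U.\tag{10}$$
So in the model, multiplication by $Z$ turns the law of $v$ into the law of the distance to the boundary. For general $\Omega$ we define
$$\delta=v(X)\,Z.$$
We show that $\delta$ shares two properties with the distance to the boundary in a convex set of inradius $1$.

**Proposition 6.** *The density of $\delta$ is continuous and nonincreasing on $(0,1)$.*

*Proof.* For $t<v$ we have $v^{-1}(1-t^\beta/s)^{-1/p'}=w^{q-1}(s-t^\beta)^{-1/p'}$. So the density of $\delta$ at $t$ is a constant multiple of $G(t^\beta)$, where
$$G(\tau)=\int_{\{s>\tau\}}(s-\tau)^{-1/p'}dm=\int_\tau^1(\sigma-\tau)^{-1/p'}f(\sigma)\,d\sigma,\qquad f(\sigma)=\int\frac{d\nu_\sigma}{p'(P-\sigma)}.$$
The function $f$ is smooth and integrable on $(0,1)$. Hence $G$ is finite and continuous there.

Fix $0<\varepsilon<\tau<1$. The function
$$k(t)=(t-\tau)^{-1/p'}-(t-\tau+\varepsilon)^{-1/p'}$$
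is positive and decreasing for $t>\tau$. The integral $\int_a^P(t-a)^{-1/p'}(P-t)^{-1/p}dt$ does not depend on $a<P$. Therefore
$$\int_\tau^P\frac{k(t)\,dt}{(P-t)^{1/p}}=\int_{\tau-\varepsilon}^\tau\frac{(t-\tau+\varepsilon)^{-1/p'}}{(P-t)^{1/p}}\,dt\le\frac{p\,\varepsilon^{1/p}}{(P-\tau)^{1/p}}.$$
Lemma 5 now gives $\int_{\{s>\tau\}}k(s)\,dm\le p\,\varepsilon^{1/p}f(\tau)$. Hence
$$\begin{aligned}
G(\tau)-G(\tau-\varepsilon)&=\int_{\{s>\tau\}}k(s)\,dm-\int_{\tau-\varepsilon}^\tau(t-\tau+\varepsilon)^{-1/p'}f(t)\,dt\\
&\le\int_{\tau-\varepsilon}^\tau(t-\tau+\varepsilon)^{-1/p'}\big(f(\tau)-f(t)\big)\,dt=O(\varepsilon^{1+1/p}).
\end{aligned}$$
The continuous function $G$ thus has nonpositive upper left Dini derivative everywhere, so it is nonincreasing. ∎

**Proposition 7.** *For $0<t<1$ we have $\mathbb P(\delta>t)\ge(1-t)^N$.*

*Proof.* **Step 1: a pointwise inequality.** Put $\xi=P/s-1\ge0$. We claim that
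$$v-x\cdot\nabla v\ge1+\xi\,\gamma(\xi),\qquad\text{where}\quad\gamma(\xi)=\frac1\beta\int_0^1(r^{-1/p}-1)(1+r\xi)^{-1-1/\beta}dr,\tag{11}$$
with equality in the model.

By concavity and Lemma 4, $v(x)+\nabla v(x)\cdot(z-x)\ge b(|z|)$ for $|z|<1$. Taking $z$ opposite to $\nabla v(x)$ gives
$$v-x\cdot\nabla v\ge b(y)+y|\nabla v|\qquad(0\le y<1).$$
Choose $y$ with $b(y)=(1+\xi)^{-1/\beta}$. In the model this means $y=|x|$, and equality holds.

The definitions give $|\nabla v|=(q\kappa/\beta)\,\xi^{1/p}$. Likewise, $|b'|=(q\kappa/\beta)\,\eta^{1/p}$ at the point where $b=(1+\eta)^{-1/\beta}$. Using $\eta$ as a parameter, we obtain
$$y|\nabla v|=\frac1\beta\int_0^\xi\Big(\frac\xi\eta\Big)^{1/p}(1+\eta)^{-1-1/\beta}d\eta,\qquad b(y)=1-\frac1\beta\int_0^\xi(1+\eta)^{-1-1/\beta}d\eta .$$
Adding these proves (11).

**Step 2: elimination of the gradient.** The product $U\,\mathsf B_{1/p',1}$ has density $(p-1)(r^{-1/p}-1)$ on $(0,1)$. Also $U\overset d=\mathsf B_{1,1/p'}\mathsf B_{1+1/p',1/p}$ by (8). Consequently
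$$\gamma(\xi)=\mathbb E\,k_0(\xi\,\mathsf B_{1,1/p'}),\qquad k_0(\xi):=\frac1{\beta(p-1)}\,\mathbb E\big(1+\xi\,\mathsf B_{1+1/p',1/p}\,\mathsf B_{1/p',1}\big)^{-1-1/\beta}.$$
The function $k_0$ is smooth, positive and decreasing. Lemma 5 with $k(t)=k_0(t/\sigma-1)$ gives
$$\int\gamma(\xi)\,d\nu_\sigma\ge\int_{\{s>\sigma\}}k_0(s/\sigma-1)\,dm .$$

Let $\chi\ge0$ be continuous on $[0,1]$. We use (9), then the last inequality, then Tonelli's theorem with the substitution $\sigma=sr^\beta$:
$$\begin{aligned}
\int_\Omega\chi(v)\,\xi\gamma(\xi)\,dx&=\frac1{p'}\int_0^1\chi(\sigma^{1/\beta})\,\sigma^{1/q-2}\int\gamma(\xi)\,d\nu_\sigma\,d\sigma\\
&\ge\int_\Omega\int_0^1\chi(rv)\,\frac\beta{p'}\,r^{\beta/q-\beta-1}k_0(r^{-\beta}-1)\,dr\,dx .
\end{aligned}$$
Let $\Pi$ be the sum of the measure $\frac\beta{p'}r^{\beta/q-\beta-1}k_0(r^{-\beta}-1)\,dr$ on $(0,1)$ and a unit mass at $r=1$. It depends only on $p$ and $q$. By (11),
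$$\int_\Omega\chi(v)\,(v-x\cdot\nabla v)\,dx\ge\int_\Omega\int\chi(rv)\,d\Pi(r)\,dx,\tag{12}$$
with equality in the model.

**Step 3: the moments of $\Pi$.** Use (12) in the model with $\chi(t)=t^j$, $j=0,1,2,\dots$. Integration by parts gives
$$\int_0^1b^j(b-yb')\,dy=\frac{j+2}{j+1}\int_0^1b^{j+1}\,dy.$$
By (10), $(j+1)\int_0^1b^j=1/\mathbb EZ^j$. Hence
$$\int r^j\,d\Pi(r)=\frac{\mathbb EZ^j}{\mathbb EZ^{j+1}}.$$
In particular $\Pi$ is finite. By linearity and polynomial approximation,
$$\mathbb E\Big[Z\int\chi(rZ)\,d\Pi(r)\Big]=\mathbb E\,\chi(Z)\qquad\text{for all }\chi\in C[0,1].\tag{13}$$

**Step 4: conclusion.** Let $\phi\in C^1[0,1]$ be nondecreasing and vanish near $0$. For $z\in(0,1)$, apply (12) with $\chi(t)=z\phi'(zt)$. Since $\phi(zv)$ has compact support in $\Omega$,
$$-\int_\Omega x\cdot\nabla\big(\phi(zv)\big)\,dx=N\int_\Omega\phi(zv)\,dx.$$
Therefore
$$\int_\Omega\big[N\phi(zv)+zv\,\phi'(zv)\big]dx\ge\int_\Omega z\int\phi'(rzv)\,d\Pi(r)\,dx .$$
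Average over $z$ with the law of $Z$, and apply (13) to $\chi(t)=\phi'(t\,v(x))$ for each $x$. This gives
$$\mathbb E\big[N\phi(\delta)+\delta\phi'(\delta)\big]\ge\mathbb E\,\phi'(\delta).$$

With $V(t)=\mathbb P(\delta>t)$, this inequality reads
$$\int_0^1\phi'(t)\,\big[NV(t)+(1-t)V'(t)\big]\,dt\ge0.$$
Since $\phi'\ge0$ is arbitrary, $V(t)/(1-t)^N$ is nondecreasing. As $V(0+)=1$, the proposition follows. ∎

**Proof of (2) and (3).** A nonincreasing probability density on $(0,1)$ is a mixture of uniform densities on intervals $(0,h)$; this is Khinchine's representation. So Proposition 6 gives $\delta\overset d=hU$ for some random variable $h\in(0,1]$.

By (10), $v(X)Z\overset d=h\,b(U)\,Z$. Dividing moments by $\mathbb EZ^j$ shows that the bounded variables $v(X)$ and $h\,b(U)$ have the same moments, hence the same law. Together with Proposition 7, this proves (2).

By (2) and (7),
$$\mathbb Eh^\beta=\ell_q(\Omega)^\beta<1.\tag{14}$$
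On the other hand, $\operatorname{ess\,sup}h=\max v=1$. So $h$ is not constant.

Finally, for every $c>0$,
$$1>\mathbb Eh^c=(c+1)\,\mathbb E\delta^c\ge(c+1)\int_0^1c\,t^{c-1}(1-t)^Ndt=\prod_{j=2}^N\Big(1+\frac cj\Big)^{-1}.\tag{15}$$
Taking $c=a\beta/q$ gives (3). ∎

## 5. Comparison of the constants, and sharpness

### 5.1 The lower bound in Theorem 2

By (14) and (15), $\ell_q(\Omega)\ge c_{N,\beta}$ under our normalization. So the inequality $\ell_q>c_{N,\beta}\,\ell_p$ follows from the next lemma. The lemma uses Payne's idea [16] of transplanting the one-dimensional eigenfunction; see [12] for $q=1$.

**Lemma 8.** *If $\max w=1$, then $\ell_p(\Omega)<1$.*

*Proof.* Let $e$ be a positive first eigenfunction of the $p$-Laplacian on $(-1,1)$. Its eigenvalue is $\mu=(\pi_{p,p}/2)^p$, and we must show that $\lambda_{p,p}(\Omega)>\mu$. Define $\Gamma$ by $e=\Gamma(\psi)$, and put $\Lambda=(\Gamma')^{p-1}$.

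We first show that $\Lambda'>0$ on $(0,1)$. The functions $z_0=(-e'/e)^{p-1}$ and $z_1=(-\psi'/\psi)^{p-1}$ increase from $0$ to $\infty$ on $[0,1)$. They satisfy
$$z_0'=\mu+(p-1)z_0^{p'},\qquad z_1'=\alpha\psi^{q-p}+(p-1)z_1^{p'}.$$
Let $\Theta(z)=\int_0^z(\mu+(p-1)t^{p'})^{-1}dt$, so that $\Theta(z_0(y))=y$.

The function $\Theta(z_1(y))-y$ vanishes at both ends of $(0,1)$. Its derivative has the sign of the increasing function $\alpha\psi^{q-p}-\mu$. It is therefore nonpositive, which means $z_1\le z_0$.

Thus $e/\psi$ is nonincreasing, and $e^{p-1}/\psi^{q-1}=(e/\psi)^{p-1}\psi^{p-q}$ is strictly decreasing. It follows that
$$\Lambda(\psi(y))=\frac{\mu\int_0^ye^{p-1}}{\alpha\int_0^y\psi^{q-1}}$$
has negative derivative in $y$. Hence $\Lambda'>0$.

The equation for $e$ says that
$$\alpha\Lambda(t)t^{q-1}-\kappa^p\Lambda'(t)(1-t^q)=\mu\Gamma(t)^{p-1}.$$
So in $\{s<1\}$ the function $W=\Gamma(w)$ satisfies
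$$-\Delta_pW=(\mu+Q)W^{p-1},\qquad Q=\kappa^p\Lambda'(w)(1-P)\,W^{1-p}.$$
By Lemma 4, $Q\ge0$ and $Q\not\equiv0$.

Let $\varphi\in C_c^\infty(\Omega)$. Multiply the equation by $|\varphi|^pW^{1-p}$ and integrate by parts over $\{s<\sigma\}$. The boundary term on $\{s=\sigma\}$ is nonpositive, because $W$ increases in the outward direction there. Picone's inequality
$$|\nabla W|^{p-2}\nabla W\cdot\nabla\big(|\varphi|^pW^{1-p}\big)\le|\nabla\varphi|^p$$
then gives, as $\sigma\uparrow1$,
$$\int_\Omega(\mu+Q)|\varphi|^p\le\int_\Omega|\nabla\varphi|^p.$$
By Fatou's lemma this extends to all $\varphi\in W_0^{1,p}(\Omega)$. Taking the positive first eigenfunction of $\Omega$ gives $\lambda_{p,p}(\Omega)>\mu$. ∎

### 5.2 Monotonicity in $q$

The unit ball of $W_0^{1,p}$ is compact in $L^p$, and $(r,\varphi)\mapsto\|\varphi\|_{L^r}$ is continuous on $[1,p]\times L^p$. Hence $\lambda_{p,r}(\Omega)$, $\pi_{p,r}$ and $\ell_r(\Omega)$ are continuous in $r\in[1,p]$. It therefore suffices to show that $r\mapsto\ell_r$ has positive lower right Dini derivative at each $q\in(1,p)$.

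Fix such a $q$, with its $w$, $\psi$ and $h$. In this subsection all norms are taken with respect to probability measures. Testing with $w$ gives
$$\ell_r\ge\frac{\pi_{p,r}}2\,\frac{\|w\|_r}{\|\nabla w\|_p},$$
with equality at $r=q$. By (2), $\|w\|_r=\|\psi\|_r\,\|h^{\beta/q}\|_r$. Therefore
$$\frac{\ell_r}{\ell_q}\ge A(r)\,\frac{\|h^{\beta/q}\|_r}{\|h^{\beta/q}\|_q},\qquad A(r)=\frac{\pi_{p,r}\|\psi\|_r}{\pi_{p,q}\|\psi\|_q}=\frac{\pi_{p,r}\|\psi\|_r}{2\|\psi'\|_p}.$$

The one-dimensional Poincaré–Sobolev inequality says that $A(r)\le1=A(q)$ for all $r\in[1,p]$. By (7), $A$ is differentiable at $q$. Hence $A'(q)=0$.

The derivative of the other factor at $r=q$ is
$$\frac{\mathbb E[h^\beta\log h^\beta]-\mathbb Eh^\beta\,\log\mathbb Eh^\beta}{q^2\,\mathbb Eh^\beta}.$$
This is positive by Jensen's inequality, since $h$ is not constant. So $r\mapsto\ell_r$ is strictly increasing on $[1,p]$. ∎

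### 5.3 Sharpness

We now drop the normalization $R=1$. Let $r_\Omega$ be the inradius. By scaling, Lemmas 4 and 8 and formulas (14) and (15) become
$$\ell_p<R\le r_\Omega,\qquad\ell_q^\beta=R^\beta\,\mathbb Eh^\beta\ge(c_{N,\beta}R)^\beta .$$

Both $\mathcal S_L$ and $\mathcal C_L$ increase to $\mathbb R^{N-1}\times(0,2)$, for which $\lambda_{p,p}=(\pi_{p,p}/2)^p$. So $\ell_p\to1$ along both families. Since $r_\Omega\le1$, also $R\to1$.

*Slabs.* Here $|\mathcal S_L|/\operatorname{Per}\mathcal S_L\to1$. By (1) and $\ell_q<\ell_p$, we get $\ell_q\to1$. Hence $\mathbb Eh^\beta\to1$, so $h\to1$ in probability. This proves sharpness of the upper bounds in Theorem 2 and in (3).

*Cones.* The perimeter of $\mathcal C_L$ is at least twice the area of its base, so $N|\mathcal C_L|\le\operatorname{Per}\mathcal C_L$. By (1), $\ell_q\le c_{N,\beta}$. Hence $\ell_q\to c_{N,\beta}$, which proves sharpness of the lower bound in Theorem 2.

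It also follows that $\mathbb Eh^\beta\to c_{N,\beta}^\beta$. By (15), this means
$$\int_0^1t^{\beta-1}\big[\mathbb P(hU>t)-(1-t)^N\big]dt\to0 .$$
The bracket lies in $[0,1]$, so it tends to zero in measure. Hence the lower bound in (15) is attained in the limit for every $c>0$. This proves sharpness of the lower bound in (3), and completes the proofs of Theorems 2 and 3. ∎

### 5.4 Proof of Theorem 1

Take $p=2$ and $q=1$. Then $\beta=2$, $\psi(y)=1-y^2$, and
$$\ell_1^2=\frac{3T}{|\Omega|},\qquad\ell_2^2=\frac{\pi^2}{4\lambda},\qquad c_{N,2}^2=\frac6{(N+1)(N+2)}.$$
Thus $F=\frac{\pi^2}{12}(\ell_1/\ell_2)^2$. Theorem 2 gives both strict bounds on $F$ and their sharpness. Since $\int_0^1\psi=2/3$, the sharp bound on $T/(|\Omega|\max u)$ is (3) with $a=1$. ∎
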